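\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathcal E}}
\def\OO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cG{{\mathcal G}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\ep{\varepsilon}

\begin{document}
\title{Picard modular forms and invariants of binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The rings of holomorphic modular forms for the groups $U(10,1)$ and $U(11,1)$
over the Eisenstein integers are determined as explicit rings of invariants of
two binary cubics and a binary sextic. The two modular varieties are shown to
be rational, and those of dimensions $12$ and $13$ to be uniruled.
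\end{abstract}
\maketitle

\section{Introduction}

Saito's flat structures for elliptic root systems \cite{Saito} are aimed at the
inversion of period maps: the parameters of a family of varieties should become
automorphic functions of its periods. Satake \cite{Satake} recalls this aim when
he expresses the flat coordinates of type $D_4^{(1,1)}$ by affine characters. He
also notes that type $E_8^{(1,1)}$ lies outside Wirthm\"uller's theorem on Jacobi
forms. Sakai \cite{Sakai} has since identified the Jacobi forms of this type with
the joint covariants of a binary quartic and a binary sextic.

In this paper we solve the inversion problem for two arithmetic groups which have
this root system at a cusp. Let $\EE$ be the ring of Eisenstein integers,
$\Lambda_n$ the unimodular Hermitian $\EE$-lattice of signature $(n,1)$, and $X_n$
the quotient of the complex $n$-ball by $U(\Lambda_n)$. For $n\ge9$ we have
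$\Lambda_n\simeq(E_8\otimes\EE)\oplus\Lambda_{n-8}$. If $\nu\in\Lambda_{n-8}$ is
primitive and isotropic, the vectors $\alpha+c\nu$, with $\alpha$ a root of $E_8$
and $c\in\EE$, form an elliptic root system of type $E_8^{(1,1)}$. Its reflections
belong to $U(\Lambda_n)$. We determine the ring of modular forms on $X_n$ for
$n=10,11$, and we prove that $X_{10},X_{11}$ are rational and that $X_{12},X_{13}$
are uniruled. The Frobenius structure itself is not used.

The case $n=2$ goes back to Picard (see Shiga \cite{Shiga}), and $n=4$ is the case
of cubic surfaces \cite{ACT1,AF}. Other ball quotients of small dimension are
treated in \cite{MOT,Maeda,WW}, and rational elliptic surfaces in \cite{HL}. The
largest Deligne--Mostow ball quotient \cite{DM} has dimension $9$, and its modular
forms are invariants of a binary form of degree $12$. Cubic threefolds give a ball
quotient of dimension $10$, different from $X_{10}$, but their invariants are
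modular forms with poles \cite{ACT2,LS}. Recently a birational period map from a
moduli space of Calabi--Yau threefolds to $X_{12}$ was described in \cite{JS};
nothing below depends on it. To our knowledge, no ring of holomorphic modular forms
on a ball of dimension greater than $9$ had been determined, and $X_{13}$ was not
known to be uniruled. We do not obtain a modular interpretation of $X_{13}$.

Section 2 introduces the modular forms and the rings of invariants, and Section 3
the two period maps. The main theorem (Theorem \ref{main}) is stated in Section 4.

Section 5 proves it from four results established afterwards. No global Torelli
theorem is assumed. Instead, the degree of each period map is bounded by comparing
the growth of the ring of invariants with the volume of $X_n$. The uniruledness
argument follows Gritsenko--Hulek \cite{GH} and Barros \cite{Barros}.

Section 6 computes the Hodge structures, and Section 7 the growth of the rings of
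invariants. Section 8 estimates the Hodge norm for $n=11$, and Section 9 constructs
a Borcherds product. Appendix A contains the lemma which identifies the lattices.

\section{Modular forms and binary forms}

\subsection{Lattices and modular forms}
Put $\EE=\ZZ[\zeta]$, $\zeta=e^{\pi i/3}$. Let $\Lambda_n=\EE^{n+1}$ with the form
$h(z,z)=-|z_0|^2+|z_1|^2+\dots+|z_n|^2$. Every unimodular Hermitian $\EE$-lattice of
signature $(n,1)$ is isometric to $\Lambda_n$ \cite{Allcock}. Put
$$
\Gamma_n=U(\Lambda_n),\quad \Omega_n=\{z\in\CC^{n+1}\mid h(z,z)<0\},\quad
X_n=\Gamma_n\backslash\Omega_n/\CC^*,
$$
and $\|z\|^2=-h(z,z)$ on $\Omega_n$. For $n\ge2$, let $M_k(n)$ be the space of
$\Gamma_n$-invariant holomorphic functions on $\Omega_n$ with
$f(\lambda z)=\lambda^{-k}f(z)$. It is zero unless $6\mid k$. Put
$M(n)=\bigoplus_kM_k(n)$.

The variety $X_n^*=\operatorname{Proj}M(n)$ is normal and is obtained from $X_n$ by
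adding finitely many cusps. Let $L$ be its ample $\QQ$-line bundle of forms of weight
one. The cusp forms are a nonzero ideal of $M(n)$, and $|f(z)|\,\|z\|^k$ is bounded
for a cusp form $f$ of weight $k$.

\subsection{Volumes}
Put $v_n=L^n$, so that $\dim M_k(n)\sim v_nk^n/n!$ for $6\mid k$. Let $\chi$ be the
nontrivial character modulo $3$. Put $\ell_j=|\zeta_\QQ(1-j)|$ for even $j$ and
$\ell_j=|L(1-j,\chi)|$ for odd $j$.

\begin{thm}[\cite{BH}, Chapter 1; see also \cite{Stuken}]\label{vol}
We have $v_n=\epsilon_n\prod_{j=2}^{n+1}(\ell_j/2)$, where $\epsilon_n=1$ for even $n$
and $\epsilon_n=3^{(n+1)/2}-(-1)^{(n+1)/2}$ for odd $n$.
\end{thm}

In the notation of \cite{BH} this number is $6\mathbf A_V(0)$. The volume of $L$ on
the stack used there is $\mathbf A_V(0)/6$, and its generic automorphism group has
order $36$. As a check, $v_4=1/155520$ agrees with the generator weights
$6,12,18,24,30$ for cubic surfaces. The numbers $\ell_2,\dots,\ell_{14}$ are
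$$
\tfrac1{12},\ \tfrac29,\ \tfrac1{120},\ \tfrac23,\ \tfrac1{252},\ \tfrac{14}3,\
\tfrac1{240},\ \tfrac{1618}{27},\ \tfrac1{132},\ \tfrac{3694}3,\ \tfrac{691}{32760},\
\tfrac{111202}3,\ \tfrac1{12}.
$$
Hence
\begin{equation}\label{values}
v_{10}=\frac{809\cdot1847}{2^{18}3^{14}5^2\,11},\qquad
v_{11}=\frac{691}{90}v_{10},\qquad v_{12}>v_{11},\qquad v_{13}=\frac{547}6v_{12}.
\end{equation}

\subsection{Rings of invariants}
Let $S^d$ be the space of binary forms of degree $d$ in $x=(x_0,x_1)$.

Let $\cP_{10}$ be the space of triples $(A,B,C)\in S^3\oplus S^6\oplus S^3$. The group
$\cG_{10}=SL_2\times(\CC^*)^2$ acts on it, with $(\mu,\lambda)$ acting by
$(\mu^4\lambda^{-1}A,\mu^6B,\lambda^3C)$. Let $R_k(10)$ be spanned by the
$SL_2$-invariant polynomials whose degrees in $A,B,C$ satisfy
$$
4d_A+6d_B=3d_C-d_A=k .
$$
These equations imply $6\mid k$ and $k=\frac32(d_A+2d_B+d_C)$.

Let $\cP_{11}$ be the space of triples $(F,G,b)\in S^3\oplus S^3\oplus S^6$. Put
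$$
\Phi=G^4+8F^3G,\quad \Theta=G^6-20F^3G^3-8F^6,\quad \Psi=F(G^3-F^3).
$$
Then $\Phi^3-\Theta^2=64\Psi^3$. Let $\cT\subset GL_2$ be the group of linear
substitutions of the pair $(F,G)$ preserving $\Phi$ and $\Theta$. It is the
Shephard--Todd group No.~4, of order $24$. Its scalars are $\pm1$, we have
$\cT/\{\pm1\}\simeq\mathfrak A_4$, and it permutes the four linear factors of $\Psi$
transitively. The group $\cG_{11}=SL_2\times\cT\times\CC^*$ acts on $\cP_{11}$, with
$\lambda$ acting by $(\lambda F,\lambda G,\lambda^2b)$. For $6\mid k$, let $R_k(11)$ be
the space of $SL_2\times\cT$-invariant polynomials of degree $2k/3$ for this
$\CC^*$-action. Put
\begin{equation}\label{R0}
R^0_k(11)=\{P\in R_k(11)\mid P(\ep^4F,\,G,\,G^2+\ep^6B)\text{ is divisible by }\ep^k\},
\end{equation}
where $B\in S^6$ and $\ep$ are variables. The sums over $k$ are graded rings $R(10)$ and
$R^0(11)\subset R(11)$.

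\section{Period maps}

For general $p\in\cP_n$ we define a finite set $\Sigma\subset\PP^1$, a local system $V$
of $\EE$-modules on $U=\PP^1\setminus\Sigma$, and a section $\eta$. The system
$V_\CC=V\otimes_\EE\CC=V^{1,0}\oplus V^{0,1}$ is a polarized variation of Hodge
structure, and $\eta$ spans $V^{1,0}$.

For $n=10$, put $\Delta=4A^3C+27B^2$. Let $\cU_{10}$ be the dense open set where
$ABC\Delta$ has only simple zeros, and put $\Sigma=\{C\Delta=0\}$. Take the first
cohomology of the elliptic curves
$$
Y^2=X^3+AC^3X+BC^4 .
$$
Tensor it with the rank one $\EE$-local system for which $\eta=C^{1/3}dX/Y$ is
single-valued. This is $V$. With $X=C^{4/3}\xi$, the Hodge norm is, up to a constant,
\begin{equation}\label{norm10}
\|\eta\|^2=|C|^{-2/3}\int_\CC|\xi^3+AC^{1/3}\xi+B|^{-1}\,d^2\xi .
\end{equation}

For $n=11$, put
$$
Z(s)=s^3-3\Phi s+2\Theta,\qquad Q_0=Z(b),\qquad Q_1=Z'(b).
$$
The discriminant of $Z$ is a constant times $\Psi^3$. Let $\cU_{11}$ be the dense open
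set where $b\ne0$ and $\Psi Q_0$ has only simple zeros. There $F,G$ are coprime, and so
are $Q_0,Q_1$. Put $\Sigma=\{Q_0=0\}$. Consider the curves
$$
y^6=(s-b)^5Z(s),\qquad \eta=ds/y ,
$$
where $s$ and $y$ have degrees $6$ and $8$ in $x$. Let $V_\CC$ be the
$\mu_6$-eigenspace of their first cohomology containing $\eta$. This is the
Deligne--Mostow system with weights $\frac16(5,1,1,1,4)$. It has rank $3$, and $V^{1,0}$
has rank $1$ \cite[\S2]{DM}. In Section 6 we choose the lattice $V$ and show that it
extends across $\Psi=0$. Up to a constant,
\begin{equation}\label{norm11}
\|\eta\|^2=\int_\CC|s-b|^{-5/3}|Z(s)|^{-1/3}\,d^2s .
\end{equation}

In both cases $\eta$ has degree $-2$ in $x$, so $\omega_p=\eta\,(x_0dx_1-x_1dx_0)$ is a
$V_\CC$-valued $1$-form on $U$. Let $j:U\to\PP^1$ be the inclusion, and put
$H_p=H^1(\PP^1,j_*V)/\mathrm{torsion}$.

\begin{thm}\label{period}
Let $n=10$ or $11$, and $p\in\cU_n$.
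\begin{enumerate}
\item With a suitable sign, the cup product makes $H_p$ isometric to $\Lambda_n$. The
class of $\omega_p$ lies in $\Omega_n$, and $\|\omega_p\|^2$ is a constant multiple of
$\int_{\PP^1}\|\eta\|^2$.
\item The resulting multivalued map $\cU_n\to\Omega_n/\CC^*$ has rank $n$.
\end{enumerate}
\end{thm}

The proof is in Section 6. In such integrals we take $|x_0|^2+|x_1|^2=1$ and use the
round metric. Modulo $\Gamma_n$, the vector $\omega_p$ is invariant under $SL_2$ and
$\cT$. The element $(\mu,\lambda)\in\cG_{10}$ multiplies it by $(\mu\lambda)^{-1}$, and
$\lambda\in\cG_{11}$ multiplies it by $\lambda^{-2/3}$.

\section{Main theorem}

\begin{thm}\label{main}
For $f\in M(n)$, put $P_f(p)=f(\omega_p)$.
\begin{enumerate}
\item The map $f\mapsto P_f$ gives isomorphisms of graded rings
$$
M(10)\simeq R(10),\qquad M(11)\simeq R^0(11).
$$
\item For $n=10,11$, the period map $\cP_n/\cG_n\dashrightarrow X_n$ is birational, and
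$X_n$ is rational.
\item The varieties $X_{12}$ and $X_{13}$ are uniruled.
\end{enumerate}
\end{thm}

Here $\cP_n/\cG_n$ denotes a variety with function field $\CC(\cP_n)^{\cG_n}$.

\section{Proof of main theorem}

We use Theorem \ref{period} and Propositions \ref{growth}, \ref{bound} and
\ref{product}.

\subsection{Modular forms as polynomials}

\begin{prop}\label{embed}
The map $f\mapsto P_f$ embeds $M(10)$ in $R(10)$ and $M(11)$ in $R^0(11)$.
\end{prop}

\begin{proof}
The function $P_f$ is holomorphic on $\cU_n$. By Theorem \ref{period} (2), it is nonzero
if $f\ne0$. By \eqref{norm10} and \eqref{norm11}, $\|\omega_p\|$ has a positive lower
bound when $p$ stays in a bounded set. If $f$ is a cusp form of weight $k$, then
$|P_f|\lesssim\|\omega_p\|^{-k}$. So $P_f$ extends to an entire function on $\cP_n$. The
transformation laws of $\omega_p$ show that it is a polynomial in $R_k(n)$.

For $n=11$, take $p=(\ep^4F,G,G^2+\ep^6B)$ with $(F,G,B)$ bounded and $0<\ep<1$. On the
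disc $|s-G^2|\le\ep^6$ we have $|s-b|\lesssim\ep^6$ and
$$
Z(s)=(s-G^2)^2(s+2G^2)+O(\ep^{12})=O(\ep^{12}).
$$
Then \eqref{norm11} gives $\|\omega_p\|^2\gtrsim\ep^{12-10-4}=\ep^{-2}$. Hence
$P_f(p)=O(\ep^k)$, which is the condition in \eqref{R0}.

Now let $f$ be arbitrary, and fix a cusp form $g\ne0$. The above applies to $f^Ng$ for
all $N\ge0$. Thus $P_f$ is a rational function, and $P_f^NP_g$ is a polynomial for all
$N$. So $P_f$ is a polynomial. For $n=11$, comparing orders in $\ep$ and letting
$N\to\infty$ gives $P_f\in R^0(11)$.
\end{proof}

\subsection{The degree of the period map}

\begin{prop}\label{degree}
The period map $\cP_n/\cG_n\dashrightarrow X_n$ is birational for $n=10,11$.
\end{prop}

\begin{proof}
An element of $\CC(\cP_n)^{\cG_n}$ is a quotient $P/P'$ of semi-invariants with the same
character. We can arrange that $P,P'\in R(n)$. To do so, multiply both by a power of
$P'$ and, for $n=10$, by a power of the discriminant of $B$ or of $C$.

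Generic $\cG_n$-orbits have dimension $15-n$. So $\CC(\cP_n)^{\cG_n}$ is a finite
extension of $\CC(X_n)$, say of degree $e$. Choose a basis $P_1/P_0,\dots,P_e/P_0$ with
all $P_i\in R_m(n)$. The sum $\sum_{i\geq1}P_iM_k(n)\subset R_{k+m}(n)$ is direct. With
$r_n$ as in Proposition \ref{growth}, we obtain $e\,v_n\le r_n$. That proposition gives
$r_n<2v_n$, so $e=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Let $P$ be a homogeneous element of $R(10)$ or $R^0(11)$, of weight $m$. By Proposition
\ref{degree}, $P=P_f$ for a meromorphic modular form $f$. Suppose that $f$ has a pole
along a prime divisor $D\subset X_n$.

Let $n=10$. Replacing $P$ by a power, we may assume that $mL$ is very ample. For
$1\le i<l$, choose forms in $M_{(l-i)m}(10)$ whose restrictions to $D$ are linearly
independent. There are at least $c(l-i)^9$ of them, for a fixed $c>0$. Multiply them by
$f^i$. Comparing pole orders along $D$, we see that these products, for all $i$, are
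linearly independent modulo $M_{lm}(10)$. Thus
$$
\dim R_{lm}(10)\ge\dim M_{lm}(10)+c'\,l^{10}
$$
for large $l$, with $c'>0$. This contradicts $r_{10}=v_{10}$.

Let $n=11$. Choose an algebraic curve in $X_{11}$ through a general point of $D$, with
generic point in the image of $\cU_{11}$. Lift it to $\cU_{11}$ after a finite cover. We
obtain an arc $p(t)\in\cU_{11}$, meromorphic at $t=0$, along which
$|P|\,\|\omega\|^m$ grows like a negative power of $|t|$. This contradicts Proposition
\ref{bound}.

Hence $f$ is holomorphic in both cases.
\end{proof}

\subsection{Rationality}
We use the no-name lemma \cite{Dolgachev}. If a group $G$ acts generically freely on
$Y$, and $W$ is a $G$-linearized vector bundle of rank $m$ on $Y$, then $W/G$ is
birational to $Y/G\times\CC^m$, and $\PP(W)/G$ to $Y/G\times\PP^{m-1}$.

\begin{proof}[Proof of Theorem \ref{main} (2)]
It remains to show that $\cP_n/\cG_n$ is rational.

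Birationally, $\cP_{10}/(\CC^*)^2$ is the space of rational functions $A^3C/B^2$. This is
a $PGL_2$-linearized $\CC^*$-bundle over $\PP(S^3)\times\PP(S^3)\times\PP(S^6)$. Fixing
$C=x_0^3+x_1^3$ identifies the quotient of the first two factors with
$\PP(S^3)/\mathfrak S_3$, and the action on them is generically free. An affine chart of
$\PP(S^3)$ is the sum of the standard and sign representations of $\mathfrak S_3$. Its
quotient is rational, so $\cP_{10}/\cG_{10}$ is rational.

Let $\bar\cG$ be the quotient of $\cG_{11}$ by the group of order $4$ acting trivially on
$\cP_{11}$. Write $\cP_{11}=W_0\oplus S^6$ with $W_0=S^3\otimes\CC^2$. The action of
$\bar\cG$ on $W_0$ is generically free. Indeed, for general $(F,G)$ the four branch values
of $F/G$ are preserved by no nontrivial element of $\mathfrak A_4$, and $F/G$ has no
nontrivial deck transformation.

Put $W_1=(S^1\otimes\CC^2)\oplus S^2$, where $\CC^*$ acts with weights $1,2$ and $\cT$ acts
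on $\CC^2$. This is a $7$-dimensional representation of $\bar\cG$. The first summand has
an open orbit with stabilizer $\mathfrak A_4$, which acts faithfully on $S^2$. So the
action on $W_1$ is generically free, and $W_1/\bar\cG$ is birational to
$\CC^3/\mathfrak A_4$. The latter is rational, being birational to
$\CC\times\PP^2/\mathfrak A_4$. Finally, we have birational equivalences
$$
\cP_{11}/\bar\cG\ \sim\ W_0/\bar\cG\times\CC^7\ \sim\ (W_0\oplus W_1)/\bar\cG\ \sim\
W_1/\bar\cG\times\CC^8 .\qedhere
$$
\end{proof}

\subsection{Uniruledness}

\begin{proof}[Proof of Theorem \ref{main} (3)]
For $m=1,2$, let $Z_m$ be the $\QQ$-divisor on $X_n^*$ whose pull-back to the ball is the
reduced sum of the mirrors $r^\perp$ with $r\in\Lambda_n$ and $h(r,r)=m$. The quotient map
is ramified along the mirrors of norm $2$. Hence
$$
K_{X_n^*}\cdot L^{n-1}\le(n+1)v_n-Z_2\cdot L^{n-1}.
$$
A vector of norm $1$ has orthogonal complement $\Lambda_{n-1}$. So these vectors form one
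orbit, and the image of their mirrors is birational to $X_{n-1}$, with ramification index
$6$. Thus $Z_1\cdot L^{n-1}=v_{n-1}/6$.

By Proposition \ref{product}, we have $Z_2\equiv15L-12Z_1$ for $n=13$, and
$Z_2\equiv27L-18Z_1$ for $n=12$. Therefore
$$
K_{X_{13}^*}\cdot L^{12}\le2v_{12}-v_{13},\qquad
K_{X_{12}^*}\cdot L^{11}\le3v_{11}-14v_{12}.
$$
Both are negative by \eqref{values}. General complete intersection curves for a multiple
of $L$ lie in the smooth locus, cover an open set, and have negative canonical degree. By
Miyaoka--Mori \cite{MM}, the variety is uniruled.
\end{proof}

\section{Hodge structures}

Let $\rho$ denote the rank of $V$. Thus $\rho=2$ for $n=10$, and $\rho=3$ for $n=11$.

\subsection{Local monodromy}

\begin{prop}\label{local}
The system $V$ satisfies the hypotheses of Lemma \ref{unimodular}, for a skew-Hermitian
form inducing its polarization.
\end{prop}

\begin{proof}
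For $n=10$ the intersection form on $V$ is unimodular. At the $12$ zeros of $\Delta$ the
fibre has type $I_1$, and the monodromy $T$ is a primitive transvection. At the $3$ zeros
of $C$ the fibre has type $IV^*$. There $T$ is a primitive cube root of unity times a
conjugate in $GL_2(\ZZ)$ of
$\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$. So $T-1$ has rank one and,
in a suitable basis, has a unit entry. Its image is therefore primitive.

For $n=11$, let $e_1,e_2,e_3$ be the roots of $Z$. Let $\gamma_i$ be the twisted cycle
given by a path from $b$ to $e_i$, the three paths meeting only at $b$. These cycles are an
$\EE$-basis of the twisted homology of $\CC\setminus\{b,e_1,e_2,e_3\}$ with supports
closed at the four points and bounded at infinity. Their span is thus invariant under
monodromy. Transporting it to cohomology by the polarization, we obtain $V$.

Let $T_i$ be the monodromy of $b$ around $e_i$. The weights at $b$ and $e_i$ add up to $1$,
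so $T_i\gamma_i=\gamma_i$. For $l\ne i$, the cycle $T_i\gamma_l-\gamma_l$ is a unit times
$(1-\zeta)\gamma_i$, and $1-\zeta$ is itself a unit. Let $\psi$ be the polarization, written
as a skew-Hermitian form over $\QQ(\zeta)$. Since $T_i$ preserves $\psi$,
$$
T_i=1+c_i\,\psi(\,\cdot\,,\gamma_i)\gamma_i,\qquad c_i\in\QQ,\qquad\psi(\gamma_i,\gamma_i)=0 .
$$
The numbers $c_i\psi(\gamma_l,\gamma_i)$, $l\ne i$, are units. So the $|c_i|$ are all equal,
and we rescale $\psi$ to make them $1$. Then $\psi$ is integral on $V$, and
$\psi(V,\gamma_i)=\EE$. Moreover $(T_i-1)V=(T_i-1)V^*=\EE\gamma_i$. The monodromy at each of
the $18$ zeros of $Q_0$ is such a $T_i$.

It remains to examine a zero of $\Psi$. The period over a segment joining two colliding
roots is $(e_i-e_l)^{2/3}$ times a holomorphic function. So their half twist acts as a
complex reflection of order $3$. The discriminant of $Z$ vanishes to order $3$, so the local
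monodromy is the cube of this reflection. It is trivial, and the variation of Hodge
structure extends.
\end{proof}

\subsection{Hodge bundles}
Let $E$ be the Deligne extension of $V_\CC\otimes\OO_U$ whose residues have eigenvalues in
$(-1,0]$. Let $E^{1,0}\subset E$ extend $V^{1,0}$, and put $E^{0,1}=E/E^{1,0}$.

\begin{prop}\label{bundles}
The section $\eta$ identifies $E^{1,0}$ with $\OO(2)$. We have
$E^{0,1}\simeq\OO(-1)^{\rho-1}$, and $V_\CC$ has no nonzero global flat section.
\end{prop}

\begin{proof}
Let $z$ be a local coordinate at a point of $\Sigma$. At a unipotent point,
$\|\eta\|^2\asymp-\log|z|$. At a zero of $C$, $\|\eta\|\asymp|z|^{-1/3}$, and the residue
has eigenvalues $-\frac13$ on $E^{1,0}$ and $0$ on $E^{0,1}$. Elsewhere, including the
zeros of $\Psi$, the norm is locally bounded above and below. By the norm estimates of
\cite{Schmid}, $\eta$ generates $E^{1,0}$ everywhere. Since $\eta$ has degree $-2$ in $x$,
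we get $E^{1,0}\simeq\OO(2)$. By the residue theorem, $\deg E=1$ for $n=10$ and $\deg E=0$
for $n=11$. So $\deg E^{0,1}=1-\rho$.

The global flat sections form a Hodge substructure \cite{Schmid}. As $\deg E^{1,0}\ne0$,
they lie in $V^{0,1}$. For $n=10$ they vanish because $E^{0,1}=\OO(-1)$. For $n=11$ they
form a local system over $\cU_{11}$, orthogonal to $\eta(x)$ at a fixed general point $x$.
The map $p\mapsto(b,\Phi,\Theta)(x)\in\CC^3$ is dominant, and the Deligne--Mostow period map
is a local isomorphism \cite[\S3]{DM}. So the lines spanned by $\eta(x)$ fill an open set,
and the flat sections vanish.

For $n=11$, the bundle $E^{0,1}$ is the kernel of the Higgs field on a polystable Higgs
bundle of degree zero, up to saturation \cite{Simpson}. A line subbundle of degree $\ge0$
would therefore be a unitary flat summand. Its local monodromies would be unipotent, hence
trivial, and it would have a global flat section. Thus $E^{0,1}\simeq\OO(-1)^2$.
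\end{proof}

\subsection{Proof of Theorem \ref{period}}
We prove (1). Each $T-1$ has rank one, and $V_\CC$ has no invariants or coinvariants. So
$H_p$ has rank $|\Sigma|-2\rho$. This is $15-4=11$ for $n=10$, and $18-6=12$ for $n=11$.

By Zucker \cite{Zucker}, $H_p\otimes_\EE\CC$ has a Hodge decomposition of weight two,
polarized by the cup product. Its part $H^{2,0}$ consists of the square integrable
holomorphic $1$-forms with values in $V^{1,0}$, and the norm on it is the $L^2$-norm. Its
part $H^{0,2}$ is $H^1(\PP^1,E^{0,1})$. By Proposition \ref{bundles} and the norm estimates
in its proof, $H^{2,0}=\CC\omega_p$ and $H^{0,2}=0$. The cup product is definite, of opposite
signs, on $H^{2,0}$ and $H^{1,1}$. It is unimodular by Proposition \ref{local} and Lemma
\ref{unimodular}. Hence $H_p\simeq\Lambda_n$.

We prove (2). Let $\delta$ be a tangent vector at $p$ with
$\nabla_\delta[\omega_p]=c[\omega_p]$. In an affine coordinate $x$, this means that
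$$
(\nabla_\delta\eta-c\eta)\,dx=\nabla\sigma
$$
for a holomorphic section $\sigma$ on $U$. The left side has at most simple poles relative to
$E$, so $\sigma$ is meromorphic. If $\sigma$ had a pole of order $m\ge1$, then $\nabla\s����$
would have one of order $m+1$, because $m$ is not an eigenvalue of the residue. So
$\sigma\in H^0(E)=H^0(E^{1,0})$. Thus $\sigma=\phi\eta$, where $\phi\,\partial_x$ is a global
vector field on $\PP^1$. After subtracting from $\delta$ the corresponding element of
$\mathfrak{sl}_2$, the line $V^{1,0}_x$ is stationary along $\delta$ for all general $x$.

For $n=10$ this says that $A^3C/B^2$ is stationary, so
$3\,\delta A/A+\delta C/C=2\,\delta B/B$. As $A,B,C$ are pairwise coprime, each of the three
ratios is constant. So $\delta$ is tangent to the orbit of $(\CC^*)^2$.

For $n=11$, the local Torelli theorem of \cite[\S3]{DM} shows that $(b,e_1,e_2,e_3)$ is
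stationary up to affine maps. Since $\sum e_i=0$, we get
$$
\delta b=\lambda b,\qquad\delta\Phi=2\lambda\Phi,\qquad\delta\Theta=3\lambda\Theta
$$
for a rational function $\lambda(x)$. The forms $\Phi,\Theta$ have no common zero, so
$\lambda$ is constant. Their Jacobian with respect to $(F,G)$ is a nonzero multiple of
$\Psi^2$, so $(\delta F,\delta G)=\frac\lambda2(F,G)$.

In both cases the kernel of the differential is tangent to the $\cG_n$-orbit. Its dimension
is at most $15-n$, which proves (2). \qed

\section{Growth of the rings of invariants}

\begin{prop}\label{growth}
For $6\mid k$ we have $\dim R_k(n)\sim r_nk^n/n!$, where
$$
r_{10}=v_{10},\qquad
r_{11}=\frac{62483}{2^{10}3^{15}5^3}=\frac{1055712768}{1032508093}\,v_{11}.
$$
\end{prop}

\begin{proof}
The ring $R(n)$ is a finitely generated domain of dimension $n+1$, and it contains $M(n)$.
Hence such an $r_n$ exists, and
$$
r_n/6=\lim_{\ep\to+0}\ep^{n+1}\sum_k\dim R_k(n)\,e^{-\ep k}.
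$$
Give the cubics weight $\frac32$ and the sextic weight $3$. Then $R(10)$ is the ring of
invariants of $SU(2)\times U(1)$, where $U(1)$ acts on $A,B,C$ with exponents $-5,-6,3$.
Likewise $R(11)$ is the ring of invariants of $SU(2)\times\cT\times\mu_4$. We apply the
Molien--Weyl formula, with the measure $2\sin^2\theta\,d\theta/2\pi$ on the maximal torus of
$SU(2)$.

An element acting nontrivially on $\cP_n$ fixes a subspace of dimension at most $11$. If its
$SU(2)$-component is central, this is clear from the dimensions $4,4,7$ of the summands.
Otherwise two adjacent weight vectors are never both fixed, and the dimension is at most $8$.
A neighbourhood of such an element contributes $O(\ep^{-11})$, which is negligible for
$n=11$. For $n=10$, integrating one factor over $U(1)$ improves this to
$O(\ep^{-10}|\log\ep|)$, which is again negligible.

There are two elements acting trivially for $n=10$, and four for $n=11$. Near each of them we
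rescale the angles by $\ep$ and use dominated convergence. Since $|\cT\times\mu_4|=96$, we
obtain $r_{10}=12I_{10}$ and $r_{11}=\frac14I_{11}$, where
\begin{align*}
I_{10}&=\iint\frac{-2\sigma^2}
{\prod_j(\frac32+j\sigma-5\tau)(\frac32+j\sigma+3\tau)\prod_l(3+l\sigma-6\tau)}
\frac{d\sigma\,d\tau}{(2\pi i)^2},\\
I_{11}&=\int\frac{-2\sigma^2}{\prod_j(\frac32+j\sigma)^2\prod_l(3+l\sigma)}\frac{d\sigma}{2\pi i}.
\end{align*}
Here $j\in\{\pm1,\pm3\}$ and $l\in\{0,\pm2,\pm4,\pm6\}$. The integrals run over the imaginary
axes and converge absolutely.

In $I_{10}$, close the $\tau$-contour to the left, around the poles
$\tau=-\frac12-\frac{j\sigma}3$. With $\sigma=6u$ this gives
$$
I_{10}=\frac{-2}{3\cdot4^46^7}\int\left[
\frac1{16}\Big(\frac1{p_1(u)}-\frac1{p_1(-u)}\Big)
-\frac1{48}\Big(\frac1{p_3(u)}-\frac1{p_3(-u)}\Big)\right]\frac{du}{2\pi i\,u},
$$
where $p_j(u)=\prod_{j'}(1+\frac{3j'+5j}2u)\prod_l(1+(l+2j)u)$. The polynomial $p_3$ has only
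negative zeros, and
$$
p_1=(1-2u)^2(1-4u)(1+u)(1+2u)(1+4u)^2(1+6u)(1+7u)(1+8u).
$$
Move the contour slightly to the right, and put $a_j=\int du/(2\pi i\,u\,p_j(u))$. The
corresponding integral with $p_j(-u)$ equals $1-a_j$. We have $a_3=0$. The residues at
$\frac14$ and $\frac12$ give $a_1=\frac{64}{2475}-\frac{1349}{437400}$. The integral in the
last formula for $I_{10}$ is therefore $\frac18(a_1-\frac13)$, and
$$
r_{10}=\frac{\frac13-a_1}{4^46^7}=\frac{1494223}{2^{18}3^{14}5^2\,11}.
$$
As $1494223=809\cdot1847$, this is $v_{10}$.

In $I_{11}$, rescale $\sigma$ by $\frac32$ and close the contour to the right. Then
$I_{11}=(\frac23)^{12}2^{-7}J$, where $J$ is the sum of the residues of
$$
\frac{2\sigma^2}{(1-9\sigma^2)^3(1-4\sigma^2)(1-\sigma^2)^3}
$$
at $\frac13,\frac12,1$. Thus
$$
J=-\frac{290871}{2048000}+\frac{512}{3375}-\frac{3281}{442368}=\frac{62483}{2^{13}3^35^3}.
$$
This gives $r_{11}$, and \eqref{values} gives its ratio to $v_{11}$.
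\end{proof}

\section{An estimate for the Hodge norm}

In this section $n=11$. Fix norms on the spaces $S^d$. For $p\in\cP_{11}$ and $x$ on the unit
sphere, put
\begin{align*}
N(p)&=\max\big(\|Q_1\|^{1/6},\ \|bQ_0\|^{1/12},\ \|Q_0\|^{1/9}\big),\\
N_x&=\max\big(|Q_1(x)|^{1/6},\ |b(x)Q_0(x)|^{1/12},\ |Q_0(x)|^{1/9}\big).
\end{align*}

\begin{lem}\label{poly}
For $P\in R^0_k(11)$ we have $|P(p)|\lesssim N(p)^k$ on $\cP_{11}$.
\end{lem}

\begin{proof}
Both sides have degree $2k/3$ for the $\CC^*$-action and are $\cT$-invariant. By compactness,
it suffices to work near a point $p_0\ne0$ with $N(p_0)=0$. At $p_0$ the form $b$ is a multiple
root of $Z$, so $\Psi=0$ identically. Using $\cT$, we may assume that $F=0$ at $p_0$. Then
$b=G^2\ne0$ at $p_0$.

Near $p_0$ write $b=G^2+B$, with $F$ and $B$ small. Then
\begin{align*}
Q_1&=6G^2B+3B^2-24GF^3,\\
Q_0&=3G^2B^2-64G^3F^3+B^3-24GF^3B-16F^6 .
\end{align*}
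The norm of a product of forms is comparable to the product of their norms. Put
$\ep=\max(\|F\|^{1/4},\|B\|^{1/6})$, and fix a small constant $\kappa>0$. If
$\|B\|^2\le\kappa\|F\|^3$, then $\|bQ_0\|\gtrsim\ep^{12}$. Otherwise $\|Q_1\|\gtrsim\ep^6$ in a
small neighbourhood of $p_0$. In both cases $N(p)\gtrsim\ep$. On the other hand, \eqref{R0}
gives $|P(p)|\lesssim\ep^k$.
\end{proof}

\begin{lem}\label{fibre}
Uniformly in $p$ and $x$, we have
$\|\eta(x)\|^2\lesssim N_x^{-2}\big(1+\log(N_x^9/|Q_0(x)|)\big)$.
\end{lem}

\begin{proof}
The substitution $s=b+Q_0/u$ turns \eqref{norm11} into
$$
\int_\CC|u|^{-4/3}\,|u^3+Q_1u^2+3bQ_0u+Q_0^2|^{-1/3}\,d^2u .
$$
Rescaling $u$ by $N_x^6$ gives the factor $N_x^{-2}$, so we may assume $N_x=1$. The roots of
the cubic are then bounded, and the largest is bounded away from $0$. The integral is uniformly
bounded outside a small disc around $0$.

Let $m$ be the larger modulus of the other two roots. Then $m\gtrsim|Q_0|$. Inside the disc, the
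region $|u|\le2m$ contributes $O(1)$, by scaling. On the rest of the disc the integrand is
$O(|u|^{-2})$. This gives the logarithmic bound.
\end{proof}

\begin{prop}\label{bound}
Let $p(t)\in\cU_{11}$ be holomorphic for small $t\ne0$ and meromorphic at $0$. For
$P\in R^0_k(11)$ we have $|P(p(t))|\,\|\omega_{p(t)}\|^k=O\big(\big|\log|t|\big|^k\big)$.
\end{prop}

\begin{proof}
Write $p=p(t)$. We may assume that $k>0$ and $P(p)\ne0$. Let $d(x)$ be the spherical distance
from $x$ to the zeros of $bQ_0Q_1$. There are at most $36$ such zeros.

Let $g_x\in SL_2$ be a rotation bringing $x$ to the origin, composed with the dilation which
magnifies by $d(x)^{-1}$ there. If a form $\phi$ of degree $m$ has no zero within distance
$d(x)$ of $x$, factorization into linear forms gives
$\|g_x\phi\|\lesssim d(x)^{-m/2}|\phi(x)|$. The forms $Q_1,bQ_0,Q_0$ have degrees $12,24,18$.
Hence $N(g_xp)\lesssim N_x/d(x)$. Since $P(g_xp)=P(p)$, Lemma \ref{poly} gives
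\begin{equation}\label{key}
N_x^{-1}\lesssim|P(p)|^{-1/k}\,d(x)^{-1}.
\end{equation}

The resultant of $Q_0$ and $Q_1$ is a nonzero meromorphic function of $t$. So there is $a>0$ such
that, for small $t$ and all $x$,
$$
|t|^a\le N_x\le|t|^{-a},\qquad|Q_0(x)|\ge|t|^ad(x)^{18},\qquad|P(p)|^{1/k}\le|t|^{-a}.
$$
The logarithm in Lemma \ref{fibre} is therefore $O(|\log|t||+|\log d(x)|)$. By \eqref{key}, the
region $d(x)\ge|t|^{3a}$ contributes $O(|P(p)|^{-2/k}\log^2|t|)$ to $\|\omega_p\|^2$. The
remaining discs contribute $O(|t|^{4a}|\log|t||)$, which is $O(|P(p)|^{-2/k})$.
\end{proof}

\section{A Borcherds product}

\begin{prop}\label{product}
We have $6Z_2+72Z_1\equiv90L$ on $X_{13}^*$, and $6Z_2+108Z_1\equiv162L$ on $X_{12}^*$.
\end{prop}

\begin{proof}
Regard $\Lambda=\Lambda_{13}$ as an even lattice of signature $(2,26)$, with quadratic form
$-h(z,z)$. Its dual is $\Lambda'=\Lambda/\sqrt{-3}$. The discriminant form has order $3^{14}$,
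level $3$ and signature $0$ modulo $8$. So the vector $e_0$ of its Weil representation is
$\Gamma_0(3)$-invariant.

Let $\eta_D$ be the Dedekind eta function, and put
$$
g(\tau)=\big(\eta_D(\tau)\eta_D(3\tau)\big)^{-12}=\sum_mc(m)q^m=q^{-2}+12q^{-1}+90+\cdots .
$$
It has weight $-12$ for $\Gamma_0(3)$, and $g|S=3^6g(\tau/3)$. We sum the translates of $g\,e_0$
over the four cosets of $\Gamma_0(3)$ in $SL_2(\ZZ)$. The element $S$ sends $e_0$ to
$3^{-7}\sum_\gamma e_\gamma$, so the result is
$$
g(\tau)\,e_0+\sum_{\gamma\in\Lambda'/\Lambda}\ \sum_{m/3\,\equiv\,-h(\gamma,\gamma)\bmod1}
c(m)\,q^{m/3}e_\gamma .
$$
The constant term of its $e_0$-component is $180$. By \cite[Theorem 13.3]{Borcherds}, it lifts
to a holomorphic product of weight $90$ with a character of finite order. For each pair
$\pm r\in\Lambda$ of norm $m\in\{1,2\}$, the product vanishes to order $c(-m)$ on each of the two
divisors orthogonal to $r$ and to $r/\sqrt{-3}$. It has no other zeros.

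Restrict the product to the ball. Each of these divisors cuts out the mirror $r^\perp$ with
multiplicity one, and each mirror comes from three pairs $\pm r$. So the restriction vanishes to
order $6c(-m)$ on the mirrors of norm $m$. This is the first relation.

Write $\Lambda_{13}=\Lambda_{12}\oplus\EE e$ with $h(e,e)=1$. Divide the form by $h(z,e)^{72}$ and
restrict it to $e^\perp$. The weight becomes $162$. The order on a mirror of norm $2$ remains $6$.
A mirror $r^\perp$ of norm $1$ also receives the six mirrors $(r+\zeta^ie)^\perp$, so its order is
$72+36=108$. No other mirror in the divisor meets the smaller ball.
\end{proof}

\appendix
\section{A lemma on the cup product}

Let $\Sigma\subset\PP^1$ be finite, and let $j:U=\PP^1\setminus\Sigma\to\PP^1$ be the inclusion.
Let $V$ be a local system of free $\EE$-modules on $U$, with a nondegenerate $\EE$-valued
skew-Hermitian form $\psi$. Let $V^*\supset V$ be the system of dual lattices.

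\begin{lem}\label{unimodular}
Suppose that for each local monodromy $T$ there is $\gamma\in V$ with
$$
\psi(V,\gamma)=\EE,\qquad(T-1)V=(T-1)V^*=\EE\gamma .
$$
Then the cup product on $H^1(\PP^1,j_*V)/\mathrm{torsion}$ is a unimodular Hermitian form.
\end{lem}

\begin{proof}
The form is Hermitian because $\psi$ is skew-Hermitian and the degree is odd. For $W=V$ or $V^*$,
put $H(W)=H^1(\PP^1,j_*W)/\mathrm{torsion}$. The group $H^1(\PP^1,j_*W)$ is the image of the first
map in the exact sequence
$$
H^1_c(U,W)\to H^1(U,W)\to\bigoplus_\Sigma W/(T-1)W .
$$
Each $\gamma$ is primitive in $V^*$, so the last term is torsion free. Hence $H(V^*)$ is saturated
in $H^1(U,V^*)/\mathrm{torsion}$. Poincar\'e duality between $H^1_c(U,V)$ and $H^1(U,V^*)$ is
perfect modulo torsion. It follows that $H(V)$ and $H(V^*)$ are dual lattices.

The finite local system $V^*/V$ has trivial local monodromy, so it extends to a constant sheaf on
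$\PP^1$. Since $(T-1)V=(T-1)V^*$, the sequence
$$
0\to j_*V\to j_*V^*\to V^*/V\to0
$$
is exact. As $H^1(\PP^1,V^*/V)=0$, we obtain $H(V)=H(V^*)$.
\end{proof}

\medskip
\noindent\textbf{Corrections to Section 6.} In the proof of Theorem \ref{period} (2), the garbled
symbol is $\nabla\sigma$. In the last paragraph of the proof of Proposition \ref{bundles}, the first
sentence should say that $E^{0,1}$ is annihilated by the Higgs field of the polystable Higgs bundle
$E^{1,0}\oplus E^{0,1}$, which has degree zero.

\end{document}
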